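\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\stab}{\mathrm{Stab}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Residually nilpotent groups without property A}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated residually torsion-free nilpotent group that does not have property A. In particular, bi-orderable groups need not be exact. For every prime $p$, we also construct a finitely generated non-exact group that is residually a finite $p$-group and in which every element has finite order. Both examples come from a sequence of graph wreath products over unipotent groups. The proof does not use small cancellation theory.
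\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

{\renewcommand{\thefootnote}{}
\footnotetext{\textbf{MSC 2020} Primary: 20F65, 20E26. Secondary: 20F50, 20F60, 46L05.}
\footnotetext{\textbf{Key words and phrases}: property A, exact group, residually nilpotent group, graph wreath product.}}

Property A is a weak form of amenability for metric spaces, introduced by Yu in \cite{Yu00} (see Definition \ref{def:A}). A finitely generated group has property A if and only if it acts amenably on some compact space, and if and only if its reduced $C^*$-algebra is exact (see \cite{HR00,GK02,Oza00}). Such groups are called exact. They embed coarsely into Hilbert space and satisfy the Novikov conjecture. The class is large: it contains amenable groups, hyperbolic groups, and linear groups over any field (see \cite{GHW05} for the last case).

The first non-exact groups were found by Gromov \cite{Gro03} (see also \cite{AD08,Osa20}). They are obtained by labelling graphs of large girth at random and applying small cancellation theory. This led to the question of which algebraic conditions are strong enough to force exactness. Coulon and Gruber \cite{CG19} showed that finite exponent is not. Brown and Ozawa asked about residual finiteness in \cite[Problem 10.4.6]{BO08}, and Osajda \cite{Osa18} constructed residually finite non-exact groups.

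This paper deals with the next question in this direction: \emph{is every finitely generated residually nilpotent group exact?} I do not know a place where it is posed in print, and the constructions above do not answer it. The finite quotients in \cite{Osa18} are supplied by the theorems of Agol and Wise \cite{Ago13,Wis21}, and there is no reason for them to be nilpotent. In fact, once the cycles of a labelled graph span the abelianization of the free group, the group that the graph defines has no non-trivial nilpotent quotient at all. We show that the answer is negative even when the nilpotent quotients are required to be torsion-free.

\begin{thm}\label{thm:zero}
There exists a residually torsion-free nilpotent group that is generated by nine elements and does not have property A.
\end{thm}

The same argument works in positive characteristic, where we can make the group periodic as well.

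\begin{thm}\label{thm:p}
For every prime $p$, there exists a finitely generated group $G$ with the following properties.
\begin{itemize}
\item[(1)] $G$ is residually a finite $p$-group.
\item[(2)] The order of every element of $G$ is a power of $p$.
\item[(3)] $G$ does not have property A.
\end{itemize}
\end{thm}

Classical embedding theorems now give non-exact groups in several other classes.

\begin{cor}\label{cor:main}
Each of the following classes contains a finitely generated non-exact group.
\begin{itemize}
\item[(1)] Groups that are residually finite $p$-groups for all primes $p$ at once.
\item[(2)] Bi-orderable groups.
\item[(3)] Subgroups of multiplicative groups of division rings.
\item[(4)] Periodic subgroups of the Nottingham group $t+t^2\FF_p[[t]]$, for any given prime $p$.
\end{itemize}
\end{cor}

By Corollary \ref{cor:main} (3), the theorem of Guentner, Higson, and Weinberger on subgroups of $\mathrm{GL}_n$ fails over division rings, already for $n=1$. We do not determine whether our groups embed coarsely into Hilbert space.

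Our obstruction to property A is the one found by Willett \cite{Wil11}, namely finite graphs of large girth whose average degree stays above $2$. As in \cite{Osa18}, we insert such graphs one at a time, and we retain the quotients found earlier by allowing each new graph to be replaced by a cover. The difference lies in the intermediate groups, which here are graph wreath products $P\rtimes Q$ with $Q$ unipotent. The vertices of the defining graph of $P$ are called walls, and a word in the generators crosses a sequence of walls. To insert a graph, we pass to a finer system of walls and declare all the walls met by the graph to commute. The holonomy of the graph then becomes solvable, while the new group is again a graph wreath product. Polynomial functions of a Magnus expansion show that distant walls along a word still do not commute, unless the word follows the inserted graph for a long time. Such words are rare enough that the next graph, chosen at random, can avoid them.

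Section \ref{sec:prelim} collects the background on property A, unipotent groups, and graph wreath products. Section \ref{sec:models} constructs the refinement of a system of walls and proves the separation result, Proposition \ref{prop:separation}. Section \ref{sec:stages} contains the inductive step, and Section \ref{sec:thin} provides the data to which this step is applied. The results stated above are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Property A and graphs of large girth}

A group with a finite generating set carries the left invariant word metric $d_G$. We use the following form of property A, which agrees with the original one by \cite{HR00}.

\begin{defn}\label{def:A}
A finitely generated group $G$ has \emph{property A} if for every $\varepsilon>0$ there exist $r>0$ and probability measures $(\xi_g)_{g\in G}$ on $G$ such that $\xi_g$ is supported in the ball of radius $r$ about $g$, and $\|\xi_g-\xi_h\|_1\le\varepsilon$ whenever $d_G(g,h)\le1$.
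\end{defn}

Graphs may have multiple edges, and two parallel edges form a cycle of length $2$. We write $V(X)$ and $E(X)$ for the sets of vertices and edges of a graph $X$, each edge being counted once. The next lemma is a version of the main result of \cite{Wil11}.

\begin{lem}\label{lem:criterion}
Let $G$ be a finitely generated group. Suppose that for every $R\ge1$ there exist a finite connected graph $X$, a regular cover $\widetilde X\to X$, and a map $f\colon V(\widetilde X)\to G$ satisfying the following conditions.
\begin{itemize}
\item[(1)] $|E(X)|\ge\frac54|V(X)|>0$, and $X$ has no cycle of length at most $R$.
\item[(2)] The deck group of $\widetilde X\to X$ is amenable.
\item[(3)] The map $f$ is at most two-to-one, and $d_G(f(x),f(x'))\le1$ whenever $x$ and $x'$ are adjacent.
\end{itemize}
Then $G$ does not have property A.
\end{lem}

\begin{proof}
Suppose that $r$ and $(\xi_g)$ are as in Definition \ref{def:A} with $\varepsilon=1/10$. Let $R$ be twice the cardinality of a ball of radius $r$, and take $X$, $\widetilde X$, and $f$ for this $R$. Let $A$ be the deck group, and fix a lift $\tilde x$ of each $x\in V(X)$. The lifts of an edge $e$ from $x$ to $x'$ join $a\tilde x$ to $aa_e\tilde x'$, where $a_e\in A$ is fixed and $a$ runs over $A$. Choose a finite non-empty set $A_0\subset A$ with $|A_0a_e\cap A_0|\ge\frac{24}{25}|A_0|$ for all $e$. The vertices $a\tilde x$ with $a\in A_0$ span a finite subgraph $Z$ with $|E(Z)|\ge\frac65|V(Z)|$.

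For $h\in G$ and $c>0$, let $Z_{h,c}$ be the subgraph of $Z$ spanned by the vertices $x$ with $\xi_{f(x)}(h)>c$. It has at most $R$ vertices, so it is a forest and $|E(Z_{h,c})|\le|V(Z_{h,c})|$. Integrating over $c$ and summing over $h$, we get
\[
|V(Z)|\ \ge\sum_{xx'\in E(Z)}\ \sum_{h\in G}\min\{\xi_{f(x)}(h),\xi_{f(x')}(h)\}\ \ge\ \frac{19}{20}|E(Z)|.
\]
This is impossible, since $\frac{19}{20}\cdot\frac65>1$.
\end{proof}

\subsection{Unipotent groups}

The following convention lets us prove Theorem \ref{thm:zero} and Theorem \ref{thm:p} together.

\begin{conv}\label{conv:field}
We fix a field $\kk$, which is either $\CC$ or $\FF_p$.
\begin{itemize}
\item[-] When $\kk=\CC$, a \emph{variety} is a complex affine variety, possibly reducible, with the Zariski topology, and a \emph{unipotent group} is a complex unipotent linear algebraic group. Actions on varieties are algebraic.
\item[-] When $\kk=\FF_p$, a \emph{variety} is a finite set and a \emph{unipotent group} is a finite $p$-group. All subsets are closed and all maps are regular.
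\end{itemize}
We write $\OO(V)$ for the algebra of regular functions from a variety $V$ to $\kk$.
\end{conv}

We have $\OO(V\times V')=\OO(V)\otimes\OO(V')$. If $Z\subset V$ is closed and $v\notin Z$, then some regular function vanishes on $Z$ and equals $1$ at $v$. The facts below are elementary for $\kk=\FF_p$ and standard for $\kk=\CC$ (see \cite{Bor91,Ros61}).

\begin{prop}\label{prop:unipotent}
Let $Q$ be a unipotent group acting on a variety $V$.
\begin{itemize}
\item[(1)] $Q$ is nilpotent. If $\kk=\CC$, then $Q$ is torsion-free.
\item[(2)] Every $Q$-orbit in $V$ is closed.
\item[(3)] Every finite subset of $\OO(V)$ lies in a finite dimensional $Q$-submodule, on which $Q$ acts algebraically.
\item[(4)] If $H\le Q$ is a closed subgroup, then $Q/H$ is a variety, and $\OO(Q/H)$ consists of the right $H$-invariant elements of $\OO(Q)$.
\item[(5)] The lengths of strictly decreasing chains of closed subgroups of $Q$ are bounded.
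\item[(6)] If $Q$ acts algebraically by automorphisms on a finite dimensional nilpotent associative $\kk$-algebra $B$, then $(1+B)\rtimes Q$ is a unipotent group.
\end{itemize}
\end{prop}

For $\kk=\CC$, (2) is the Kostant--Rosenlicht theorem, and (5) holds because closed subgroups of $Q$ are connected.

\subsection{Graph wreath products}

We set $d=3$ if $\kk=\CC$, and $d=2p+1$ if $\kk=\FF_p$. Elements of $\Sigma=\{1,\dots,d\}$ are called \emph{colors}.

\begin{defn}\label{def:wreath}
Let a group $Q$ act on a set $V$, and let $D\subset V\times V$ be a reflexive, symmetric, $Q$-invariant relation. Put $Y=V\times\Sigma$, with $Q$ acting on the first factor. Let $P$ be the group with generators $x_y$ ($y\in Y$) and relations
\[
[x_{v,\sigma},x_{v',\sigma'}]=1\qquad\big((v,v')\in D,\ \ \sigma,\sigma'\in\Sigma\big),
\]
together with $x_y^p=1$ ($y\in Y$) when $\kk=\FF_p$. We define $L=P\rtimes Q$ by $qx_yq^{-1}=x_{qy}$.
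\end{defn}

Thus $P$ is a graph product of copies of $\ZZ^d$ or $(\ZZ/p\ZZ)^d$, and $L$ is a graph wreath product in the sense of Kropholler and Martino \cite{KM16}. Nothing about these groups will be needed beyond their presentations.

\section{Models and their refinements}\label{sec:models}

For the rest of the paper, $F$ is the free group on the set
\[
S=\{s_{a,\sigma}\mid a\in\{1,2,3\},\ \sigma\in\Sigma\}.
\]
In Section \ref{subsec:models}, we describe the homomorphisms from $F$ to graph wreath products that we work with. Section \ref{subsec:basic} explains how to pass from one of them to a finer one. Section \ref{subsec:separation} gives a criterion for two of the new walls not to commute.

\subsection{Models, walls, and selections}\label{subsec:models}

\begin{defn}\label{def:model}
A \emph{model} $M$ consists of the following data.
\begin{itemize}
\item[(1)] A unipotent group $Q$ acting with finitely many orbits on a variety $V$. Points of $V$ are called \emph{walls}.
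\item[(2)] A closed, reflexive, symmetric, $Q$-invariant relation $D\subset V\times V$.
\item[(3)] Walls $v_1,v_2,v_3$ and a homomorphism $\pi\colon F\to Q$ such that $\pi(s_{a,\sigma})$ fixes $v_a$ for all $a$ and $\sigma$.
\end{itemize}
With $Y$, $P$, and $L$ as in Definition \ref{def:wreath}, we define $\varphi\colon F\to L$ by $\varphi(s_{a,\sigma})=x_{v_a,\sigma}\,\pi(s_{a,\sigma})$. The data of a model $M'$ are written $Q',V',D'$, and so on.
\end{defn}

\begin{defn}
Let $u=u_1\cdots u_N$ be a word, where $u_i=s_{a_i,\sigma_i}^{\varepsilon_i}$ and $\varepsilon_i=\pm1$. The \emph{walls} and the \emph{colored walls} of $u$ in a model $M$ are
\[
w_i(u)=\pi(u_1\cdots u_{i-1})v_{a_i}\in V,\qquad y_i(u)=(w_i(u),\sigma_i)\in Y\qquad(1\le i\le N).
\]
We write $w_i$ and $y_i$ when $u$ is understood.
\end{defn}

Since $x_{v_a,\sigma}$ commutes with $\pi(s_{a,\sigma})$, we have
\begin{equation}\label{eq:phi}
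\varphi(u)=x_{y_1}^{\varepsilon_1}\cdots x_{y_N}^{\varepsilon_N}\,\pi(u).
\end{equation}

\begin{rem}\label{rem:subword}
A subword always consists of consecutive letters. The colored walls of the subword $u_{i+1}\cdots u_j$ are the translates of $y_{i+1},\dots,y_j$ by $\pi(u_1\cdots u_i)^{-1}$. Those of $u^{-1}$ are the translates of $y_N,\dots,y_1$ by $\pi(u)^{-1}$, because $\pi(u_i)$ fixes $v_{a_i}$.
\end{rem}

\begin{defn}\label{def:refinement}
A \emph{refinement} of a model $M$ is a model $M'$ together with
\begin{itemize}
\item[(1)] a surjective regular homomorphism $\tau\colon Q'\to Q$ with $\tau\pi'=\pi$,
\item[(2)] a $\tau$-equivariant regular map $t\colon V'\to V$ with $t(v_a')=v_a$ for $a=1,2,3$,
\item[(3)] a homomorphism $\iota\colon L\to L'$ with $\iota\varphi=\varphi'$.
\end{itemize}
\end{defn}

Refinements can be composed. For every word $u$ we have $t(w_i'(u))=w_i(u)$, so walls of $u$ that are distinct in $M$ remain distinct in $M'$. The maps $\tau$ and $\iota$ go in opposite directions, and give
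\begin{equation}\label{eq:kernels}
\ker\varphi\subset\ker\varphi'\subset\ker\pi'\subset\ker\pi.
\end{equation}
Hence a refinement keeps both the relations that hold in $L$ and the nilpotent quotient $\pi(F)$.

\begin{defn}\label{def:selection}
A \emph{selection} in a model $M$ is a subset $\Theta\subset Y$ such that $Q\cdot\Theta^m$ is closed in $Y^m$ for every $m\ge1$, where $Q$ acts diagonally. A word $u$ of length $m$ is \emph{carried} by $\Theta$ if $(y_1(u),\dots,y_m(u))\in Q\cdot\Theta^m$. We also put
\[
P_\Theta=\la x_y\mid y\in\Theta\ra\le P,\qquad H_\Theta=P_\Theta\rtimes\{q\in Q\mid q\Theta=\Theta\}\le L.
\]
Finally, $\Lambda(\Theta)$ is the set of elements of $F$ represented by a word $u$ such that $\pi(u)\Theta=\Theta$ and $y_i(u)\in\Theta$ for all $i$.
\end{defn}

By Remark \ref{rem:subword}, $\Lambda(\Theta)$ is a subgroup of $F$, and \eqref{eq:phi} gives $\varphi(\Lambda(\Theta))\subset H_\Theta$.

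\begin{rem}\label{rem:pullback}
Every finite subset of $Y$ is a selection by Proposition \ref{prop:unipotent} (2). Let $M'$ be a refinement of $M$, and let $\Theta'\subset Y'$ be the preimage of a selection $\Theta$ under $t\times\mathrm{id}_\Sigma$. As $\tau$ is surjective, $Q'\cdot(\Theta')^m$ is the preimage of $Q\cdot\Theta^m$. Therefore $\Theta'$ is a selection that carries the same words as $\Theta$. Moreover, $\Lambda(\Theta)\subset\Lambda(\Theta')$.
\end{rem}

\subsection{The basic refinement}\label{subsec:basic}

Let $M$ be a model, $\Theta$ a possibly empty selection, $n\ge1$ an integer, and $W\subset\OO(Y)$ a finite dimensional $Q$-submodule. We build a refinement $M'=M(\Theta,n,W)$ from these data.

Let $e(y)\in W^*$ be the evaluation at $y\in Y$. These vectors span $W^*$, and $qe(y)=e(qy)$ for $q\in Q$. Let $\A=\bigoplus_{r=0}^n\A_r$ be the quotient of the tensor algebra of $W^*$ by the ideal generated by all tensors of degree $n+1$ and all products
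\[
e(v,\sigma)\,e(v',\sigma')\qquad\big((v,v')\in D,\ \ \sigma,\sigma'\in\Sigma\big).
\]
Products of the vectors $e(y)$ are called \emph{monomials}. They span $\A$. The group $Q$ acts on the nilpotent algebra $\A_+=\bigoplus_{r\ge1}\A_r$, so
\[
Q'=(1+\A_+)\rtimes Q
\]
is a unipotent group. Let $\tau\colon Q'\to Q$ be the projection. The relations of $\A$ show that
\[
\rho(x_y)=1+e(y)\quad(y\in Y),\qquad\rho(q)=q\quad(q\in Q)
\]
defines a homomorphism $\rho\colon L\to Q'$. Since $e(y)^2=0$, we have $\rho(x_y^{-1})=1-e(y)$.

For $v\in V$, let $B_v\subset\A_+$ be the non-unital subalgebra generated by the vectors $e(v',\sigma)$ with $(v,v')\in D$ and $\sigma\in\Sigma$. Then $U_v=1+B_v$ is a closed subgroup of $1+\A_+$, and $q(U_v)=U_{qv}$. Define
\[
V'=\{(v,zU_v)\mid v\in V,\ z\in1+\A_+\},\qquad t(v,zU_v)=v,\qquad j(v)=(v,U_v).
\]
The group $Q'$ acts on $V'$ by $(z_0q)\cdot(v,zU_v)=(qv,z_0\,q(z)U_{qv})$. Its orbits are the preimages under $t$ of the $Q$-orbits in $V$, and the stabilizer of $j(v)$ is the closed subgroup $U_v\rtimes\stab_Q(v)$. By Proposition \ref{prop:unipotent} (4), we can regard $V'$ as a variety, namely the disjoint union of finitely many homogeneous spaces of $Q'$. The map $t$ is then regular.

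Let $T\subset V$ be the projection of $\Theta$, and put
\[
\R=\{(j(v),j(v'))\mid(v,v')\in D\}\ \cup\ \{(j(v),\rho(b)j(v'))\mid v,v'\in T,\ b\in P_\Theta\}.
\]
The relation $Q'\cdot\R$ is reflexive, symmetric, and $Q'$-invariant. We define $D'$ to be its closure in $V'\times V'$. Lastly, we set $v_a'=j(v_a)$ and $\pi'=\rho\varphi$.

\begin{lem}\label{lem:basic}
These data define a refinement $M'=M(\Theta,n,W)$ of $M$ with the following properties.
\begin{itemize}
\item[(1)] The group $\varphi'(\Lambda(\Theta))$ is solvable. It is finite if $\kk=\FF_p$.
\item[(2)] If $\Theta=\emptyset$, then $(t\times t)(D')\subset D$.
\item[(3)] If $\kk=\FF_p$, then the exponent of $Q'$ is at most $pn$ times that of $Q$.
\item[(4)] For every word $u$ and every $i$, we have
\[
w_i'(u)=\big(w_i,\ (1+\varepsilon_1e(y_1))\cdots(1+\varepsilon_{i-1}e(y_{i-1}))\,U_{w_i}\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
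If $(v,v')\in D$, then $\rho(x_{v',\sigma})$ lies in $U_v$ and hence fixes $j(v)$. In particular, $\pi'(s_{a,\sigma})=\rho(x_{v_a,\sigma})\pi(s_{a,\sigma})$ fixes $v_a'$, so $M'$ is a model. Conditions (1) and (2) of Definition \ref{def:refinement} hold by construction. Define $\iota$ on generators by
\[
\iota(x_{v,\sigma})=x_{j(v),\sigma}\,\rho(x_{v,\sigma}),\qquad\iota(q)=\rho(q).
\]
For $(v,v')\in D$, the four elements $x_{j(v),\sigma}$, $x_{j(v'),\sigma'}$, $\rho(x_{v,\sigma})$, and $\rho(x_{v',\sigma'})$ of $L'$ commute with each other. Therefore $\iota$ respects the defining relations of $P$, including the power relations. It respects the action of $Q$ because $\rho(q)j(v)=j(qv)$. Thus $\iota$ is a homomorphism, and we see on $S$ that $\iota\varphi=\varphi'$.

(1) The set $C=\rho(P_\Theta)j(T)$ is $\rho(H_\Theta)$-invariant and satisfies $C\times C\subset D'$. Hence $K=\la x_{c,\sigma}\mid c\in C,\ \sigma\in\Sigma\ra$ is abelian, and
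\[
\varphi'(\Lambda(\Theta))\subset\iota(H_\Theta)\subset K\rtimes\rho(H_\Theta).
\]
The last group is abelian-by-nilpotent, and it is finite when $\kk=\FF_p$.

(2) The set $(t\times t)^{-1}(D)$ is closed, $Q'$-invariant, and contains $\R$.

(3) Let $p^k$ be the least power of $p$ greater than $n$. Then $p^k\le pn$, and $(1+\alpha)^{p^k}=1+\alpha^{p^k}=1$ for all $\alpha\in\A_+$.

(4) Apply $\rho$ to \eqref{eq:phi} for the word $u_1\cdots u_{i-1}$, and let the result act on $j(v_{a_i})$.
\end{proof}

\begin{rem}
The map $\rho$ is a truncated Magnus expansion. The set $V'$ is a unipotent counterpart of the vertex set of the extension graph of Kim and Koberda \cite{KK13}; see \cite{Oya24} for the extension graph of a graph product and the action of the graph wreath product on it. The map $\iota$ records the walls crossed by a path, as in the work of Haglund and Wise \cite{HW08}. The case $n=1$ corresponds to taking a homology cover (compare \cite{Wis21,AGS12}).
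\end{rem}

\subsection{Separation of walls}\label{subsec:separation}

\begin{defn}\label{def:chain}
Let $u$ be a word of length $N$. A \emph{chain} for $u$ in a model $M$ is a sequence $I=(i_1,\dots,i_r)$ with $r\ge1$ and $1<i_1<\dots<i_r<N$ such that no two consecutive terms of $(w_1,w_{i_1},\dots,w_{i_r},w_N)$ form a pair in $D$. For any sequence $J=(j_1,\dots,j_r)$ of indices, we write $y_J=(y_{j_1},\dots,y_{j_r})$.
\end{defn}

\begin{prop}\label{prop:separation}
Let $\Theta$ be a selection in a model $M$, and let $u$ be a word of length $N$ whose walls $w_1,\dots,w_{N-1}$ are distinct. Let $I_1,\dots,I_m$ be chains for $u$, where $m\ge1$. Denote their lengths by $r_1,\dots,r_m$, put $r=r_1+\dots+r_m$, and suppose that
\[
(y_{I_1},\dots,y_{I_m})\notin Q\cdot\Theta^r.
\]
Then there is a finite set $W_0\subset\OO(Y)$ such that $(w_1'(u),w_N'(u))\notin D'$ in $M(\Theta,n,W)$ whenever $W\supset W_0$ and $n\ge\max_kr_k$.
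\end{prop}

\begin{proof}
Let $Z$ be the set of points $(v,\eta_1,\dots,\eta_m,v')$ of $V\times Y^{r_1}\times\dots\times Y^{r_m}\times V$ that satisfy at least one of the following conditions.
\begin{itemize}
\item[(i)] For some $k$, two consecutive terms of the sequence formed by $v$, the walls of $\eta_k$, and $v'$ make a pair in $D$.
\item[(ii)] $(\eta_1,\dots,\eta_m)\in Q\cdot\Theta^r$.
\item[(iii)] The point equals $(w_1,y_{J_1},\dots,y_{J_m},w_N)$, where each $J_k$ is a strictly increasing sequence of length $r_k$ in $\{1,\dots,N-1\}$ and $(J_1,\dots,J_m)\ne(I_1,\dots,I_m)$.
\end{itemize}
The set $Z$ is closed, because $D$ is closed, $\Theta$ is a selection, and (iii) describes a finite set. By the hypotheses, $(w_1,y_{I_1},\dots,y_{I_m},w_N)\notin Z$. Choose a regular function $\Phi$ that equals $1$ at this point and vanishes on $Z$. There is a finite set $W_0\subset\OO(Y)$ such that
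\[
\Phi\in\OO(V)\otimes(\operatorname{span}W_0)^{\otimes r}\otimes\OO(V).
\]

Let $W\supset W_0$ and $n\ge\max_kr_k$. For fixed $v$ and $v'$, we view $\Phi(v,\,\cdot\,,v')$ as a linear form on $(W^*)^{\otimes r}$. By (i), it descends to a multilinear form $\Phi_{v,v'}$ on $\A_{r_1}\times\dots\times\A_{r_m}$. Writing $z_{[i]}$ for the component of degree $i$ of $z\in\A$, we obtain a regular function
\[
\psi(v,z,v')=\Phi_{v,v'}(z_{[r_1]},\dots,z_{[r_m]})
\]
on $V\times(1+\A_+)\times V$.

Multiply $z$ by an element of $U_v$ on the left and by an element of $U_{v'}$ on the right. Each $z_{[r_k]}$ then changes by a linear combination of monomials whose first wall is $D$-related to $v$ or whose last wall is $D$-related to $v'$. By (i), this does not change $\psi(v,z,v')$. Hence
\[
\Psi\big((v,zU_v),(v',z'U_{v'})\big)=\psi(v,z^{-1}z',v')
\]
is a well-defined function on $V'\times V'$. Its pullback to $Q'\times Q'$ under any pair of orbit maps is regular, so $\Psi$ is regular by Proposition \ref{prop:unipotent} (4).

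Every point of $Q'\cdot\R$ has the form $(z_0q)\cdot(j(v),\rho(b)j(v'))$ with $b\in P_\Theta$, where possibly $b=1$. The value of $\Psi$ there is $\psi(qv,\rho(qbq^{-1}),qv')$. Every component of positive degree of $\rho(qbq^{-1})$ is a linear combination of monomials in the vectors $e(y)$ with $y\in q\Theta$. So this value is zero by (ii). Thus $\Psi$ vanishes on $Q'\cdot\R$, and therefore on $D'$.

On the other hand, Lemma \ref{lem:basic} (4) gives
\begin{align*}
\Psi(w_1'(u),w_N'(u))
&=\psi\big(w_1,\ (1+\varepsilon_1e(y_1))\cdots(1+\varepsilon_{N-1}e(y_{N-1})),\ w_N\big)\\
&=\sum_{J_1,\dots,J_m}\pm\,\Phi(w_1,y_{J_1},\dots,y_{J_m},w_N),
\end{align*}
where $J_k$ runs over the strictly increasing sequences of length $r_k$ in $\{1,\dots,N-1\}$. By (iii), the sum is $\pm1$. Hence $(w_1'(u),w_N'(u))\notin D'$.
\end{proof}

\section{Imposing relations}\label{sec:stages}

This section is devoted to Proposition \ref{prop:step}, the inductive step of the construction. We first formulate the condition that is maintained during the induction. It says that, along most words, nearby walls are distinct and walls at a certain distance are not related by $D$.

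\subsection{Admissible words and stages}

\begin{defn}
A word $s_{a_1,\sigma_1}^{\varepsilon_1}\cdots s_{a_N,\sigma_N}^{\varepsilon_N}$ with $N\ge1$ is \emph{alternating} if $a_{i+1}\ne a_i$ and $\varepsilon_{i+1}=-\varepsilon_i$ for all $i<N$. Its \emph{shape} is the sequence $(a_i,\varepsilon_i)_{i=1}^N$. Given a set $\F$ of alternating words, an alternating word is \emph{$\F$-admissible} if it has no subword in $\F$. We omit $\F$ when it is understood.
\end{defn}

There are $3\cdot2^N$ shapes of length $N$, and each is the shape of $d^N$ words.

\begin{defn}\label{def:stage}
A \emph{stage} is a triple $(M,\F,\ell)$, where $M$ is a model, $\F$ is a finite set of alternating words, and $\ell\ge1$ is an integer, such that the following hold.
\begin{itemize}
\item[(1)] $\sum_{u\in\F}d^{-|u|}<1/10$, where $|u|$ is the length of $u$.
\item[(2)] The walls of each word in $\F$ are distinct.
\item[(3)] The walls of each admissible word of length at most $2\ell$ are distinct.
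\item[(4)] If $u$ is admissible and $\ell\le j-i<2\ell$, then $(w_i(u),w_j(u))\notin D$.
\end{itemize}
The stage has \emph{range} $\Delta$ if the walls of each admissible word of length at most $\Delta$ are distinct.
\end{defn}

\begin{rem}\label{rem:initial}
Let $M_0$ be the model in which $Q$ is trivial, $V=\{v_1,v_2,v_3\}$ has three points, and $D$ is the diagonal. Then $(M_0,\emptyset,1)$ is a stage.
\end{rem}

\begin{rem}\label{rem:persist}
If $(M,\F,\ell)$ is a stage of range $\Delta$, then so is $(M(\emptyset,n,W),\F,\ell)$ for all $n$ and $W$. Indeed, distinct walls remain distinct, and condition (4) is preserved by Lemma \ref{lem:basic} (2).
\end{rem}

\begin{rem}\label{rem:gaps}
Every integer that is at least $\ell$ is a sum of integers in $[\ell,2\ell)$. So, if $u$ is admissible and $j-i\ge\ell$, there are indices $i=i_0<i_1<\dots<i_r=j$ with $(w_{i_{k-1}},w_{i_k})\notin D$ for all $k$. In particular, if $u$ has length $N$, then every index in $[1+\ell,N-\ell]$ belongs to a chain for $u$.
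\end{rem}

\begin{lem}\label{lem:range}
For every stage $(M,\F,\ell)$ and every integer $\Delta\ge1$, there is a refinement $M'$ of $M$ such that $(M',\F,\ell)$ is a stage of range $\Delta$. If $\kk=\FF_p$, we can arrange that the exponent of $Q'$ is at most $p^\Delta$ times that of $Q$.
\end{lem}

\begin{proof}
Every stage has range $2\ell$. By Lemma \ref{lem:basic} (3), it suffices to show that a range $k\ge2\ell$ can be increased to $k+1$ by passing to some $M(\emptyset,1,W)$.

Let $u$ be an admissible word of length $k+1$. Its only walls that may coincide are $w_1$ and $w_{k+1}$. If they do, then the one-term sequence $(1+\ell)$ is a chain for $u$ by Definition \ref{def:stage} (4). Proposition \ref{prop:separation} with $\Theta=\emptyset$ then gives $(w_1'(u),w_{k+1}'(u))\notin D'$, provided $W$ contains a certain finite set. In particular, these two walls are distinct. There are only finitely many words $u$ to consider, so one $W$ works for all of them by Proposition \ref{prop:unipotent} (3). Remark \ref{rem:persist} completes the proof.
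\end{proof}

\subsection{The inductive step}

\begin{defn}\label{def:thin}
Let $(M,\F,\ell)$ be a stage and $\Theta$ a selection in $M$. Let $\nu_m$ be the number of admissible words of length $m$ carried by $\Theta$. We call $\Theta$ \emph{thin} if $\nu_md^{-m}\to0$ as $m\to\infty$.
\end{defn}

\begin{prop}\label{prop:step}
Let $\Theta$ be a thin selection for a stage $(M,\F,\ell)$. Then there is a stage $(M',\F',\ell')$ such that $M'$ is a refinement of $M$ and $\varphi'(\Lambda(\Theta))$ is solvable. If $\kk=\FF_p$, then $\varphi'(\Lambda(\Theta))$ is also finite.
\end{prop}

\begin{proof}
Choose $m\ge1$ with $\sum_{u\in\F}d^{-|u|}+\nu_md^{-m}<1/10$. Let $\F'$ consist of the words in $\F$ and the $\F$-admissible words of length $m$ carried by $\Theta$. Put $\ell'=m+2\ell$. By Lemma \ref{lem:range} and Remark \ref{rem:pullback}, we may replace $M$ by a refinement and $\Theta$ by its preimage, and thereby assume that $(M,\F,\ell)$ has range $2\ell'$.

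We take $M'=M(\Theta,2\ell',W)$, with $W$ to be specified. The assertions about $\varphi'(\Lambda(\Theta))$ follow from Lemma \ref{lem:basic} (1). For the triple $(M',\F',\ell')$, condition (1) of Definition \ref{def:stage} holds by the choice of $m$. Conditions (2) and (3) hold because the walls in question are already distinct in $M$.

It remains to secure condition (4). By Remark \ref{rem:subword}, it is enough to treat the first and last walls of an $\F'$-admissible word $u$ of length $N$, where $\ell'<N\le2\ell'$. The word $u$ is $\F$-admissible, and $\ell+m\le N-\ell$. By Remark \ref{rem:gaps}, for each $k\in\{1,\dots,m\}$ there is a chain $I_k$ for $u$ in $M$ that contains the index $\ell+k$. Suppose that all entries of $(y_{I_1},\dots,y_{I_m})$ belong to a single translate $q\Theta$. Then the subword $u_{\ell+1}\cdots u_{\ell+m}$ is carried by $\Theta$, so it belongs to $\F'$. This contradicts the $\F'$-admissibility of $u$.

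Therefore Proposition \ref{prop:separation} applies to $u$. It gives $(w_1'(u),w_N'(u))\notin D'$ as soon as $W$ contains a certain finite set. We choose $W$ to contain these sets for all of the finitely many words $u$.
\end{proof}

\section{Construction of thin selections}\label{sec:thin}

We need two kinds of thin selections. Those in Proposition \ref{prop:graph} are responsible for the failure of property A. Those in Proposition \ref{prop:power} produce torsion and are used only for Theorem \ref{thm:p} (2).

\subsection{Graphs of large girth}

\begin{lem}\label{lem:function}
Let $(M,\F,\ell)$ be a stage, $T\subset V$ a finite non-empty set, and $\theta\colon T\to\Sigma$ a map. Then $\Theta=\{(v,\theta(v))\mid v\in T\}$ is a thin selection.
\end{lem}

\begin{proof}
By Proposition \ref{prop:unipotent} (5), there is $h$ such that every chain of closed subgroups of $Q$ has at most $h$ strict inclusions. Fix a shape of length $m$. For $0\le i\le m$, call $(c_1,\dots,c_i)\in T^i$ \emph{realized} if there are a word $u$ of this shape and $q\in Q$ with $qy_k(u)=(c_k,\theta(c_k))$ for all $k\le i$. The realized sequences form a rooted tree under extension.

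A realized sequence $(c_1,\dots,c_i)$ with $i<m$ determines the first $i$ letters of $u$, and hence the walls $w_1,\dots,w_{i+1}$. The possible elements $q$ lie in one left coset of the closed subgroup $K_i=\bigcap_{k\le i}\stab_Q(w_k)$, where $K_0=Q$. If $K_i$ fixes $w_{i+1}$, then the sequence has at most one child. Otherwise it has at most $|T|$ children, and $K_{i+1}\ne K_i$. The second case occurs at most $h$ times along any branch, so there are at most $|T|^h$ realized sequences of length $m$.

Every carried word of the given shape is determined by such a sequence. Thus $\nu_m\le3\cdot2^m|T|^h$, and the lemma follows from $d\ge3$.
\end{proof}

In a graph whose edges are oriented and labelled by $S$, every path spells a word. An edge traversed against its orientation contributes the inverse of its label.

\begin{prop}\label{prop:graph}
Let $(M,\F,\ell)$ be a stage of range $R+1$. Then there exist a thin selection $\Theta$ and a finite connected graph $X$, with oriented edges labelled by $S$, satisfying the following conditions.
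\begin{itemize}
\item[(1)] $V(X)\subset Q\times\{\pm1\}$, and every edge with label $s$ goes from a vertex $(q,+1)$ to $(q\pi(s),-1)$.
\item[(2)] $|E(X)|\ge\frac54|V(X)|$, and $X$ has no cycle of length at most $R$.
\item[(3)] $X$ has a vertex $o$ with first coordinate $1$, and every closed path at $o$ spells an element of $\Lambda(\Theta)$.
\end{itemize}
\end{prop}

\begin{proof}
The group $\pi(F)$ is nilpotent, hence amenable. Choose a finite non-empty set $B\subset\pi(F)$ such that $q\pi(S)\subset B$ for at least $\frac{19}{20}|B|$ elements $q\in B$. Put $T=\{qv_a\mid q\in B,\ 1\le a\le3\}$, and choose $\theta\colon T\to\Sigma$ uniformly at random.

Define a graph $X_0$ with vertex set $B\times\{\pm1\}$ as follows. For $q\in B$ and $a\in\{1,2,3\}$, let $s=s_{a,\theta(qv_a)}$. If $q\pi(s)\in B$, we draw an edge with label $s$ from $(q,+1)$ to $(q\pi(s),-1)$, and we say that it has type $a$. Then $|E(X_0)|\ge\frac{57}{20}|B|$.

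Since $q\pi(s)v_a=qv_a$, an edge of type $a$ at any vertex $(q',\pm1)$ has color $\theta(q'v_a)$. So each vertex meets at most one edge of each type, and non-backtracking paths spell alternating words. Moreover, if a path starting at $(q,\pm1)$ spells a word $u$ with colors $\sigma_i$, then
\begin{equation}\label{eq:read}
qw_i(u)\in T\quad\text{and}\quad\theta(qw_i(u))=\sigma_i\qquad\text{for all $i$.}
\end{equation}

Call a vertex \emph{bad} if some path starting there spells a word in $\F$. The first letter of the word determines the second coordinate of that vertex. For fixed $q\in B$ and $u\in\F$, the walls $qw_i(u)$ are distinct, so \eqref{eq:read} has probability at most $d^{-|u|}$. The expected number of bad vertices is therefore less than $|B|/10$. Fix $\theta$ for which there are at most $|B|/10$ bad vertices, and delete them. What remains has at most $2|B|$ vertices and at least $(\frac{57}{20}-\frac3{10})|B|>\frac52|B|$ edges. So one of its components $X$ satisfies $|E(X)|\ge\frac54|V(X)|$.

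Every non-backtracking path in $X$ spells an admissible word. Suppose that $X$ has a cycle of length $k\le R$. Going around it once and repeating the first edge, we obtain an admissible word $u$ of length $k+1$ with $\pi(u_1\cdots u_k)=1$ and $u_{k+1}=u_1$. Then $w_{k+1}(u)=w_1(u)$, contrary to the assumption on the range. This proves (1) and (2).

Let $\Theta=\{(v,\theta(v))\mid v\in T\}$. After translating $X$ and $\Theta$ on the left by the same element of $Q$, we may assume that some vertex $o$ has first coordinate $1$. The selection $\Theta$ is thin by Lemma \ref{lem:function}. If a closed path at $o$ spells $u$, then $\pi(u)=1$, and $y_i(u)\in\Theta$ for all $i$ by \eqref{eq:read}. This proves (3).
\end{proof}

\subsection{Powers of an element}

In this subsection, $\kk=\FF_p$ and $d=2p+1$. The next lemma shows that a single refined wall determines almost all of an admissible word leading to it.

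\begin{lem}\label{lem:determine}
Let $(M,\F,\ell)$ be a stage of range $\Delta>\ell$, and let $M'=M(\emptyset,\Delta,\OO(Y))$. Suppose that $u$ and $\bar u$ are admissible words of length $\Delta$ with the same shape, and that $w_\Delta'(u)=w_\Delta'(\bar u)$. Then their first $\Delta-\ell$ letters agree.
\end{lem}

\begin{proof}
Here the vectors $e(y)$ form a basis of $\OO(Y)^*$. Hence $\A$ has a basis consisting of the monomials of degree at most $\Delta$ in which no two consecutive walls form a pair in $D$. By Lemma \ref{lem:basic} (4), the two words have the same last wall $w$ in $M$, and
\[
z=\prod_{i<\Delta}\big(1+\varepsilon_ie(y_i(u))\big)\qquad\text{and}\qquad\bar z=\prod_{i<\Delta}\big(1+\varepsilon_ie(y_i(\bar u))\big)
\]
satisfy $z\in\bar zU_w$. So $z-\bar z$ is a linear combination of monomials whose last wall is $D$-related to $w$.

Suppose that the words first differ at a position $i\le\Delta-\ell$. Then $y_i(u)$ and $y_i(\bar u)$ have the same wall and different colors. The walls of $\bar u$ are distinct, so $y_i(u)$ is not a colored wall of $\bar u$. Take indices $i=i_0<\dots<i_r=\Delta$ for $u$ as in Remark \ref{rem:gaps}, and consider the basis monomial
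\[
\mu=e(y_{i_0}(u))\cdots e(y_{i_{r-1}}(u)).
\]
Its coefficient in $\bar z$ is $0$. Its coefficient in $z$ is $\pm1$, because the walls of $u$ are distinct. But the last wall of $\mu$ is not $D$-related to $w$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:power}
Let $(M,\F,\ell)$ be a stage and let $g\in F\setminus\{1\}$. Then there exist a refinement $M'$ of $M$ such that $(M',\F,\ell)$ is a stage, and a thin selection $\Theta$ for this stage such that $\Lambda(\Theta)$ contains a positive power of $g$.
\end{prop}

\begin{proof}
Represent $g$ by a word of length $\lambda$, and let $\kappa$ be the exponent of $Q$. Since $d/2>p$, we can choose $\Delta>\ell$ such that
\begin{equation}\label{eq:Delta}
\big(\lambda\kappa\,p^{\Delta+1}\Delta\big)^{1/(\Delta-\ell)}<d/2.
\end{equation}
Apply Lemma \ref{lem:range} to reach range $\Delta$, and then pass to the refinement in Lemma \ref{lem:determine}. Call the resulting model $M'$. By Remark \ref{rem:persist}, $(M',\F,\ell)$ is a stage. By Lemma \ref{lem:basic} (3), the exponent $\kappa'$ of $Q'$ is at most $\kappa p^{\Delta+1}\Delta$.

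Let $T\subset V'$ be the set of walls of the word $g^{\kappa'}$, and put $\Theta=T\times\Sigma$. Then $g^{\kappa'}\in\Lambda(\Theta)$ and $|T|\le\lambda\kappa'$.

To show that $\Theta$ is thin, put $k=\Delta-\ell$. Fix a shape of length $m$ and an element $q\in Q'$, and consider the admissible words $u$ of this shape with $qw_i'(u)\in T$ for all $i$. Suppose that the first $jk$ letters of $u$ are known and that $jk+\Delta\le m$. Then the point $qw_{jk+\Delta}'(u)\in T$ determines the last wall in $M'$ of the subword $u_{jk+1}\cdots u_{jk+\Delta}$. By Lemma \ref{lem:determine}, it determines the next $k$ letters of $u$. After at most $m/k$ such choices, fewer than $\Delta$ letters remain. Hence
\[
\nu_m\le3\cdot2^m\,|Q'|\,|T|^{m/k}\,d^\Delta,
\]
and $\nu_md^{-m}\to0$ by \eqref{eq:Delta}.
\end{proof}

\section{Non-exactness of the limit groups}\label{sec:proofs}

We now iterate Proposition \ref{prop:step} and deduce the statements of Section \ref{sec:intro}.

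\begin{proof}[Proof of Theorem \ref{thm:zero} and Theorem \ref{thm:p}]
Enumerate $F\setminus\{1\}=\{g_1,g_2,\dots\}$. Starting from the stage in Remark \ref{rem:initial}, we perform the following operations for $R=1,2,\dots$ in turn.
\begin{itemize}
\item[(a)] Use Lemma \ref{lem:range} to reach range $R+1$. Take a graph $X_R$ and a thin selection $\Theta_R$ from Proposition \ref{prop:graph}, and apply Proposition \ref{prop:step} to $\Theta_R$.
\item[(b)] If $\kk=\FF_p$, apply Proposition \ref{prop:power} to $g_R$, and apply Proposition \ref{prop:step} to the resulting selection.
\end{itemize}
This produces a sequence of models $M_0,M_1,M_2,\dots$, each refining the previous one, with homomorphisms $\pi_i\colon F\to Q_i$ and $\varphi_i\colon F\to L_i$. Define
\[
G=F\Big/\bigcap_{i\ge0}\ker\pi_i.
\]
The group $G$ is generated by the $3d$ images of the elements of $S$, and it embeds in $\prod_iQ_i$. It is therefore residually torsion-free nilpotent when $\kk=\CC$, and residually a finite $p$-group when $\kk=\FF_p$.

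By \eqref{eq:kernels}, we have $\ker\varphi_i\subset\ker\pi_j$ for all $i$ and $j$. So $G$ is a quotient of $\varphi_i(F)$ for every $i$. Consequently, the image of each $\Lambda(\Theta_R)$ in $G$ is solvable. When $\kk=\FF_p$, operation (b) shows in the same way that every element of $G$ has finite order. This order is a power of $p$, since $G$ is residually a $p$-group.

It remains to check the hypotheses of Lemma \ref{lem:criterion}. Fix $R$, write $X=X_R$, and let $M_i$ be the model in which $X$ was constructed. Condition (1) of that lemma is Proposition \ref{prop:graph} (2). Reading labels defines a homomorphism from the fundamental group of $X$ at $o$ to $G$. By Proposition \ref{prop:graph} (3), its image is solvable. Let $\widetilde X\to X$ be the regular cover corresponding to its kernel. The deck group is then amenable, which is condition (2).

A vertex of $\widetilde X$ is represented by a path in $X$ starting at $o$. Let $f$ send this vertex to the element of $G$ spelled by the path. The map $f$ is well defined, and adjacent vertices have images at distance at most $1$. Suppose that two paths from $o$ spell the same element of $G$ and that their endpoints have the same second coordinate. Since $\pi_i$ factors through $G$, Proposition \ref{prop:graph} (1) shows that the endpoints coincide. The two paths then differ by a closed path that spells the identity of $G$, so they represent the same vertex of $\widetilde X$. Thus $f$ is at most two-to-one, and condition (3) holds. By Lemma \ref{lem:criterion}, $G$ does not have property A.
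\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1)--(3), we use the group $G$ of Theorem \ref{thm:zero}.

(1) A finitely generated torsion-free nilpotent group is residually a finite $p$-group for every prime $p$ by \cite{Gru57}. Hence the same holds for $G$.

(2) Torsion-free nilpotent groups are bi-orderable, and bi-orderability passes to direct products and subgroups (see \cite{BMR77}). Hence $G$ is bi-orderable.

(3) By the Mal'cev--Neumann theorem \cite{Neu49}, the group algebra of a bi-orderable group over a field embeds in a division ring. We apply this to $G$.

(4) Every countably based pro-$p$ group embeds in the Nottingham group over $\FF_p$ by \cite{Cam97}. The group of Theorem \ref{thm:p} embeds in a countable product of finite $p$-groups, which is such a group.
\end{proof}

\end{document}
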